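\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\Vbar}{\overline{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\gS}{\mathfrak{S}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Ind}{\operatorname{Ind}}
\newtheorem{ithm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\begin{document}
\title[A formula for the reduction]{A formula for the reduction modulo $p$ of de Rham representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the semisimplified reduction modulo $p$ of a de Rham representation in terms of its filtered module, for every prime, base field, dimension, weight and slope. The tame inertia weights are given by the limiting shape of the $p$-adically largest minor of an explicit matrix, and the Frobenius eigenvalues are read off from a Newton polygon.
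\end{abstract}
\maketitle

\section{Introduction}
In \cite{BG09,BG13} Buzzard and Gee computed, for odd $p$, the reductions of the $2$-dimensional crystalline representations $V_{k,a}$ of $G_{\Q_p}$ of slope between $0$ and $1$. The problem behind those papers is to write down the reduction of a Galois representation in terms of its filtered module. We give a formula which does this in general.

Let $p$ be any prime, and write $v$ for the valuation on $\overline{\Q}_p$ with $v(p)=1$. Let $K\subset\overline{\Q}_p$ be finite over $\Q_p$, with ramification index $e$, residue field of order $q=p^f$, maximal unramified subfield $K_0$ and uniformiser $\pi$. Let $L$ be a finite extension of $K_0$ with integers $\cO$. Let $V$ be an $n$-dimensional semistable representation of $G_K$ over $L$, and let $\Vbar$ be its semisimplified reduction over $\Fpbar$. After a twist, the Hodge--Tate weights lie in $[0,h]$ for some integer $h\ge1$ (the cyclotomic character has weight $1$). Put $D=D_{\mathrm{st}}(V)$, and let $D_0\subset D$ be the $n$-dimensional subspace on which the two actions of $K_0$ agree. Choose \emph{any} basis $\epsilon_1,\dots,\epsilon_n$ of $D_0$.

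For $m\ge0$, consider the following conditions on $y=\sum_xy_xu^x\in D_0[u]$:
\begin{equation}\tag{$*_m$}
\sum_{x\ge0}\pi^x\otimes(x-N)^j\varphi^t(y_{b+p^{m-t}x})\in\Fil^{-j}(K\otimes_{K_0}D)
\end{equation}
for $1\le t\le m$, $0\le b<p^{m-t}$ and $0\le j<h$. In coordinates these are $d_m$ linear equations, say, and they are independent by the Chinese remainder theorem. If $\nu\in\Z_{\ge0}^n$ has sum $d_m$, let $\Delta_m(\nu)$ be the minor of this system formed from the columns $u^x\epsilon_i$ with $x<\nu_i$. Let $\nu(m)$ be the $\nu$ for which $v(\Delta_m(\nu))$ is least, taking the lexicographically largest in case of a tie.

Write $K_r$ for the unramified extension of $K$ of degree $r$. For $\kappa\in\Q$, let $r(\kappa)$ be the least $r\ge1$ with $(q^r-1)\kappa\in\Z[1/p]$, and define
\[\psi_\kappa:G_{K_{r(\kappa)}}\to\Fpbar^\times,\qquad g\mapsto\overline{g(\pi^\kappa)/\pi^\kappa}.\]
Here $\pi^\kappa=(\pi^{1/j})^i$ if $\kappa=i/j$ in lowest terms. On the inertia group $I_K$, the character $\psi_{1/(q^r-1)}$ is the fundamental character $\omega_{fr}$, and $\psi_\kappa$ is trivial exactly when $\kappa\in\Z[1/p]$. Our first result, proved in Corollary~\ref{cor:inertia}, is the following.

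\begin{ithm}\label{thm:1}
For each $i$ the integers $\nu_i(m)-p\nu_i(m-1)$ lie in $[0,eh]$ and form an eventually periodic sequence. Thus $\kappa_i=\lim_m\nu_i(m)/p^m$ is rational, and
\[\Vbar|_{I_K}\cong\psi_{\kappa_1}\oplus\dots\oplus\psi_{\kappa_n}.\]
In particular, if $n!\mid r$ and $q^r\ge eh$, then for every sufficiently large multiple $m$ of $fr$,
\[\Vbar|_{I_K}\cong\bigoplus_{i=1}^n\omega_{fr}^{\lceil(q^r-1)\nu_i(m)/q^{2r}\rceil}.\]
\end{ithm}

Concretely, take $K=\Q_p$, $\pi=p$ and $V=V_{k,a}$. Then $D$ is the space of sequences $\xi$ with $\xi(t-2)-a\xi(t-1)+p^{k-1}\xi(t)=0$, and $(*_m)$ reads
\[\sum_xx^jp^xy_{b+p^{m-t}x}(t)=0\qquad(0\le j\le k-2).\]
In the coordinates $\xi(1),\xi(2)$, the $\Delta_m(\nu)$ are polynomials in $a$ over $\Q$, and the inertial type of $\Vbar_{k,a}$ is decided by which of them are largest. When $a=0$ the equations decouple and $\nu_1(m)=(k-1)(p^{m-1}+p^{m-3}+\cdots)$, which gives the familiar answer $\omega_2^{p(k-1)}\oplus\omega_2^{k-1}$.

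The same equations determine the action of Frobenius. Suppose we are given a set $J$ with $\{0,n\}\subset J\subset\{0,\dots,n\}$ and non-zero monomials $\bar w_ju^{x_j}$ over $\Fpbar$ for $j\in J$. Take a side of the lower convex hull of the points $(q^j,x_j)$, with slope $\kappa$ and first index $j_0$, and put $r=r(\kappa)$. Every $j$ on this side is congruent to $j_0$ modulo $r$, so we can form the polynomial $P(T)=\sum\bar w_jT^{(j-j_0)/r}$, summed over these $j$. The \emph{representation attached to the monomials} is
\[\bigoplus_{\text{sides}}\ \bigoplus_{P(\lambda)=0}\Ind_{G_{K_r}}^{G_K}(\psi_\kappa\mu_\lambda).\]
Roots are counted with multiplicity, and $\mu_\lambda$ is the unramified character sending geometric Frobenius to $\lambda$.

For $y\in D_0[u]$ and $0\le j\le n$, put $y^{(j)}=\sum_x\varphi^{fj}(y_x)u^{q^jx}$ and
\[W_j(y)=(-1)^j\det\bigl(y^{(0)},\dots,\widehat{y^{(j)}},\dots,y^{(n)}\bigr)\in L[u].\]
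For $F=\sum F_xu^x$ put $v_s(F)=\min_x(v(F_x)+sx)$. The \emph{$s$-leading term} of $F$ is the term of lowest degree attaining this minimum. Our second result is Corollary~\ref{cor:frob}.

\begin{ithm}\label{thm:2}
Let $m$ be a sufficiently large multiple of $f$. Among the solutions of $(*_m)$ with coefficients in $\bigoplus\cO\epsilon_i$, let $y$ be any one minimising $v_{1/m}(W_n(y))$. Let $w_ju^{x_j}$ be the $(1/m)$-leading term of $W_j(y)$, and let $J=\{j:v(w_j)=v(w_n)\}$. Then $0\in J$, and $\Vbar$ is the representation attached to the monomials $\overline{(w_j/w_n)}\,u^{x_j}$, $j\in J$.
\end{ithm}

Both theorems extend to all de Rham representations; see Corollary~\ref{cor:dR}.

Earlier explicit answers concern special families. For $V_{k,a}$ they cover large slopes \cite{BLZ,BL} and various ranges of small slopes (see for example \cite{Gha,BGV,GM}), while \cite{LTXZ} determines the slopes of the crystalline lifts of generic reducible representations. Certain families over unramified fields and in dimension $3$ are treated in \cite{Guz,Liu}. For unramified $K$ and any $n$, Bhatt, Gee and Kisin \cite{BGK} constrain the inertial types which can occur for crystalline representations of given weights.

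Caruso and Lubicz \cite{CL} give a polynomial time algorithm for the reduction of any given semistable representation, which works by constructing a Frobenius-stable lattice in its Breuil--Kisin module. What is new here is that no such lattice has to be found: the inertial type is visible in the valuations of fixed determinants, computed in an arbitrary basis. We do not claim a faster algorithm, and we do not evaluate these determinants uniformly in the weights, as would be needed for a table like that of \cite{BG13}. We also give no a priori bound on $m$, although Corollary~\ref{cor:periodic} gives a finite test certifying that the period in Theorem~\ref{thm:1} has been reached.

The integral solutions of $(*_m)$ are, up to normalisation, the lattices $\beta_m$ of Genestier and Lafforgue \cite{GL}, and the fact that they stay at bounded distance from a Breuil--Kisin module is essentially theirs (see also \cite[\S1.2]{CL}). We show that these lattices converge to a periodic cycle, together with the flags coming from the ordered basis. In the limit we obtain a Frobenius matrix for $V$, over an unramified extension of $K$, which is triangular modulo $p$ and whose diagonal is recorded by the $\nu(m)$.

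\subsection{Notation}
Let $\varpi$ be a uniformiser of $L$, and put $\F=\cO/\varpi$ and $\gS=\cO[[u]]$. Let $\cO_\cE$ be the $p$-adic completion of $\gS[1/u]$, and $\cE=\cO_\cE[1/p]$. We write $\phi$ for the $L$-linear substitution $u\mapsto u^p$, so that $v_s(\phi F)=v_{ps}(F)$. For a matrix, $v_s$ denotes the minimum over the entries. We identify $D_0$ with $L^n$, and let $\Phi$ be the matrix of $\varphi^f$ on $D_0$. Finally, $\cI\subset\Mat_n(\cO[u])$ is the ring of matrices which are upper triangular modulo $\varpi$. Such a matrix has \emph{exponents} $\nu$ if its diagonal reduces to $(u^{\nu_1},\dots,u^{\nu_n})$.

\section{Elementary lemmas}
We begin with two facts about polynomials.

\begin{lemma}\label{lem:remainder}
Let $E\in\cO[u]$ be monic with $E\equiv u^e\pmod p$. Then the remainder of $u^x$ on division by $E^h$ has $v_0\ge(x+1)/e-h$.
\end{lemma}
\begin{proof}
Put $j=\lfloor x/e\rfloor$, so that $j+1\ge(x+1)/e$. The remainder is integral, so we may assume $j\ge h$. Then $u^x\in(E,p)^j\subset(E^h,p^{j+1-h})$.
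\end{proof}

\begin{lemma}\label{lem:hermite}
Let $M\subset L[u]^n$ be a submodule of codimension $d$, whose quotient is killed by a distinguished polynomial. For $\nu\in\Z_{\ge0}^n$ of sum $d$, let $\Delta(\nu)$ be the determinant of the vectors $u^x\epsilon_i$ $(x<\nu_i)$ in $L[u]^n/M$. Let $\mu$ be the lexicographically largest $\nu$ minimising $v(\Delta(\nu))$.
\begin{enumerate}
\item There is $Y\in\cI$ with exponents $\mu$ and $YL[u]^n=M$.
\item If $Y\in\cI$ has exponents $\mu'$ and $YL[u]^n=M$, then $\mu'=\mu$ and $Y\cO[u]^n=M\cap\cO[u]^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $\cO$-module $Q=\cO[u]^n/(M\cap\cO[u]^n)$ is finitely generated and torsion-free, hence free of rank $d$. We compute determinants in a basis of $Q$. Let $Q_i\subset Q/\varpi$ be the $\F[u]$-span of $\epsilon_1,\dots,\epsilon_i$, and write $Q_i/Q_{i-1}\cong\F[u]/u^{\rho_i}$. The $u^x\epsilon_i$ with $x<\rho_i$ form a basis of $Q$, so $\Delta(\rho)$ is a unit. Every $\Delta(\nu)$ is integral, and if it is a unit then $\nu_1+\dots+\nu_i\le\dim Q_i$ for all $i$. Hence $\rho=\mu$.

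(1) Let $Q'\subset\cO[u]^n$ be the $\cO$-span of these monomials, and let the $i$th column of $Y$ be the unique element of $M\cap(u^{\mu_i}\epsilon_i+Q')$. Since $u^{\mu_i}\epsilon_i$ maps into $Q_{i-1}$, the matrix $Y$ lies in $\cI$ and has exponents $\mu$. The module $Q'+Y\cO[u]^n$ contains the $\epsilon_i$ and is stable under $u$, so it equals $\cO[u]^n$. As $Q'\cap M=0$, we get $YL[u]^n=M$.

(2) Since $Y$ is injective modulo $\varpi$, its cokernel is $\varpi$-torsion-free, and so equals $Q$. Triangularity then gives $Q_i/Q_{i-1}\cong\F[u]/u^{\mu_i'}$.
\end{proof}

\section{Breuil--Kisin modules: definitions and lemmas}
Here we collect what we need from \cite{Fon,Kis}. Fix a compatible system $\pi^\flat\in\mathbb{C}_p^\flat$ of $p$-power roots of $\pi$, with stabiliser $G_\infty\subset G_K$. As $G_\infty$ surjects onto the tame quotient of $G_K$, its action determines $\Vbar$. We identify $u$ with $[\pi^\flat]$, put $\ell=\log(u/\pi)$, and take $B_{\mathrm{st}}=B_{\mathrm{cris}}[\ell]\subset B_{\mathrm{dR}}$ with $N=d/d\ell$.

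The map $\phi^f$ extends $\cO$-linearly to $\cO\otimes_{W(\F_q)}W(\mathbb{C}_p^\flat)$. For $A\in\GL_n(\cO_\cE)$ put
\[T(A)=\{z\in(\cO\otimes_{W(\F_q)}W(\mathbb{C}_p^\flat))^n:\phi^f(z)=Az\}.\]
By \cite[\S A1]{Fon} this is a representation of $G_\infty$, free of rank $n$ over $\cO$. Its formation is exact, and commutes with duality and with reduction modulo $\varpi$. If $f\mid R$ and $L\supset W(\F_{p^R})$, we write $T_R$ for the same construction over $K_{R/f}$, with $\phi^R$ in place of $\phi^f$. Then $T_R(\phi^{R-f}(A)\cdots\phi^f(A)A)$ is the restriction of $T(A)$.

Let $E$ be the minimal polynomial of $\pi$ over $K_0$. Let $E_t\in\cO[u]$ be its image under the embedding through which $K_0$ acts on $\varphi^t(D_0)$. Let $\Lambda_t$ be the set of $y\in L[u]^n$ such that
\[\exp(-\ell N)\sum_x(\pi\exp\ell)^x\otimes\varphi^t(y_x)\in\Fil^0(K[[\ell]]\otimes_{K_0}D).\]
This is an $L[u]$-module containing $E_t^hL[u]^n$, and $\Phi\Lambda_{t+f}=\Lambda_t$. The coefficient of $\ell^j/j!$ above is $\sum_x\pi^x\otimes(x-N)^j\varphi^t(y_x)$. Writing $\phi^*M=\bigoplus_{b<p}u^b\phi(M)$, we see that the solution space of $(*_m)$ is
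\begin{equation}\label{eq:Mm}
M_m=\bigcap_{t=1}^m(\phi^*)^{m-t}\Lambda_t=\Lambda_m\cap\phi^*M_{m-1},\qquad M_0=L[u]^n.
\end{equation}

\begin{prop}[Kisin]\label{prop:kisin}
There are $n\times n$ matrices $X_t$ of power series over $L$ converging on $v(u)>0$, and matrices $A_t\in\Mat_n(\gS)$, for $t\in\Z$, with the following properties.
\begin{enumerate}
\item We have $X_t=\phi(X_{t-1})A_t$, $\Phi X_{t+f}=X_t$, $A_{t+f}=A_t$ and $E_t^hA_t^{-1}\in\Mat_n(\gS)$.
\item The matrix $X_t$ is invertible on $v(u)>1/e$. At each zero of $E_t$, its columns generate the same module as $\Lambda_t$ over the completed local ring.
\item If $A=\phi^{f-1}(A_1)\cdots\phi(A_{f-1})A_f$, then $V|_{G_\infty}\cong T(A)[1/p]$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal M$ be the dual of the module $\mathcal M(D^*)$ of \cite[\S1.2]{Kis}. Via $y\mapsto\exp(-\ell N)y$, it consists of the $D$-valued functions on the open unit disc which satisfy the above $\Fil^0$ condition at the zeros of $E$, and its Frobenius pullbacks at the zeros of the $\varphi^i(E)$. It satisfies $E^h\varphi^*\mathcal M\subset\mathcal M\subset\varphi^*\mathcal M$.

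Choose a stable $\cO$-lattice in $V$. By \cite[1.3.8, 1.3.13, 2.1.5, 2.1.15]{Kis}, $\mathcal M$ is the base change of a finite free $W(\F_q)[[u]]$-module $\mathfrak M$ which satisfies the same inclusions, and whose \'etale $\varphi$-module is that of this lattice. By \cite[2.1.12]{Kis}, $\cO$ acts on $\mathfrak M$. The summand corresponding to $\varphi^t(D_0)$ is maximal Cohen--Macaulay over the regular ring $\gS$, hence free. Choose a basis of each of the $f$ summands, and let $X_t$ express it in terms of the $\varphi^t(\epsilon_i)$.
\end{proof}

The next lemma is the classical Newton polygon argument for additive polynomials; compare \cite{LeB}. Put $\Psi=A^{-1}\phi^f$, acting on $\cE^n$.

\begin{lemma}\label{lem:newton}
Suppose that $z,\Psi z,\dots,\Psi^{n-1}z$ is a basis of $\cE^n$, and that $\sum_{j=0}^nU_j\Psi^jz=0$ with $U_j\in\cE$ and $U_n\ne0$. Then every $U_j/U_n$ lies in $\cO_\cE$, and $U_0/U_n$ is a unit. Moreover $\Vbar$ is the representation attached to the lowest terms $\bar w_ju^{x_j}$ of the non-zero reductions $\overline{U_j/U_n}\in\F((u))$.
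\end{lemma}
\begin{proof}
The $\cO_\cE$-span of all the $\Psi^jz$ is bounded, so it is a $\Psi$-stable lattice. The determinant of $\Psi$ on it is a unit, since $\det A$ is one. It therefore corresponds to a $G_\infty$-stable lattice $T'\subset V$. Modulo $\varpi$, once some $\Psi^jz$ lies in the span of its predecessors, so do all later ones. Hence the first $n$ form a basis of the lattice, which proves the first assertion. It also identifies the dual of $T'/\varpi$ with
\[S=\Bigl\{\xi\in\F\otimes_{\F_q}\mathbb{C}_p^\flat:\sum_j\overline{(U_j/U_n)}\,\phi^{fj}(\xi)=0\Bigr\}.\]

We may enlarge $L$. Filter $S$ by $u$-adic valuation. Suppose that $\xi\in S$ has leading term $cu^{-\kappa}$, with $0\ne c\in\F\otimes_{\F_q}\Fpbar$. The $j$th summand has valuation $x_j-q^j\kappa$, and the minimum must occur twice, so $\kappa$ is the slope of a side. If $P$ is the polynomial of this side and $\sigma$ is the $q$-power map on $\Fpbar$, then $P(\sigma^r)c=0$.

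By the normal basis theorem, the kernel of $P(\sigma^r)$ on $\F\otimes_{\F_{q^r}}\Fpbar$ has dimension $\deg P$, and $\sigma^r$ acts on it with characteristic polynomial $P$. This ring is one of $r$ factors of $\F\otimes_{\F_q}\Fpbar$, which $G_\infty$ permutes transitively. So the space of $cu^{-\kappa}$ with $P(\sigma^r)c=0$ has semisimplification $\bigoplus_\lambda\Ind(\psi_\kappa\mu_\lambda)^{-1}$. The dimensions $r\deg P$ add up to $n=\dim S$, so these spaces are exactly the graded pieces of $S$. Now take duals.
\end{proof}

\section{Computations with Hecke modifications}
By \eqref{eq:Mm}, $M_m$ is obtained from $\phi^*M_{m-1}$ by a modification at the zeros of $E_m$. We first choose bases adapted to this.

\begin{lemma}\label{lem:Y}
There are $Y_m,B_m\in\cI$ with $Y_0=1$, $Y_m=\phi(Y_{m-1})B_m$, $E_m^hB_m^{-1}\in\cI$ and $Y_m\cO[u]^n=M_m\cap\cO[u]^n$. The exponents of $Y_m$ are $\nu(m)$. Those of $B_m$ are $c(m):=\nu(m)-p\nu(m-1)$, and they lie in $[0,eh]$.
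\end{lemma}
\begin{proof}
Given $Y_{m-1}$, the module $\phi(Y_{m-1})^{-1}M_m$ lies between $E_m^hL[u]^n$ and $L[u]^n$. Let $B_m$ be the matrix provided for it by Lemma~\ref{lem:hermite}(1), with exponents $c$. By Lemma~\ref{lem:hermite}(2), $E_m^hB_m^{-1}$ is integral. Its reduction is upper triangular with diagonal entries $u^{eh-c_i}$, so $c_i\le eh$. Now apply Lemma~\ref{lem:hermite}(2) to $Y_m$, whose exponents are $p\nu(m-1)+c$.
\end{proof}

Put $g_m=Y_m^{-1}X_m$ and $s_m=1/(ep^{m-1})$, so that
\begin{equation}\label{eq:g}
g_m=B_m^{-1}\phi(g_{m-1})A_m.
\end{equation}

\begin{lemma}\label{lem:bounded}
The matrices $g_m^{\pm1}$ are analytic on the disc $v(u)>1/(ep^m)$, and there is $C\ge0$ with $v_{s_m}(g_m^{\pm1})\ge-C$ for all $m$. Moreover $v(\det g_m(0))$ is independent of $m$.
\end{lemma}
\begin{proof}
The first claim holds for $g_0=X_0$. By induction and \eqref{eq:g}, it holds for $g_m$ away from the zeros of $E_m$. These zeros have valuation $1/e$, whereas $L[u]^n/\phi^*M_{m-1}$ is supported in $v(u)\le1/(ep)$. So at each of them both $Y_m$ and $X_m$ generate $\Lambda_m$, and $g_m$ is invertible there too.

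For $m\ge1$ we have $v_{s_m}(E_m)=p^{1-m}$. Since $A_m$, $B_m$, $E_m^hA_m^{-1}$ and $E_m^hB_m^{-1}$ are integral, \eqref{eq:g} gives
\[v_{s_m}(g_m^{\pm1})\ge v_{s_{m-1}}(g_{m-1}^{\pm1})-hp^{1-m},\]
and these losses have finite sum. Finally, $\det A_m$ and $\det B_m$ divide $E_m^{hn}$ in $\gS$, and by \eqref{eq:g} they vanish to the same order at each zero of $E_m$. Their ratio is therefore a unit of $\gS$, which gives the last claim.
\end{proof}

In particular the coefficient of $u^x$ in $g_m^{\pm1}$ has valuation at least $-C-s_mx$. As $L$ is locally compact, every subsequence of $(g_m)$ has a coefficientwise limit point $g$. Any such $g$ lies in $\GL_n(\gS[1/p])$, with $v_0(g^{\pm1})\ge-C$.

For a positive multiple $R$ of $f$, put
\[G_m=Y_m^{-1}\Phi^{R/f}Y_{m+R}=g_mg_{m+R}^{-1}.\]
This lies in $\Mat_n(L[u])$, because $\Phi^{R/f}M_{m+R}\subset M_m$ by \eqref{eq:Mm}. By Lemma~\ref{lem:bounded}, $\det G_m(0)$ is a unit. We also have
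\begin{equation}\label{eq:G}
B_mG_m=\phi(G_{m-1})B_{m+R}.
\end{equation}
Say that a matrix is \emph{good to order $\alpha$} if it is congruent modulo $u^\alpha$ to an element of $\cI$. The following gain of precision is of the same kind as those used for descent in \cite{CL,BL}.

\begin{lemma}\label{lem:gain}
Suppose that $C'\ge0$ and $v_{s_m}(G_m)\ge-C'$ for all $m$. Suppose that $G_{m_0}$ is good to order $\alpha$, for some integers $m_0\ge3$ and $\alpha>4e(C'+h)$. Then for every $m>m_0$ the matrix $G_m$ is good to order $\lceil(3/2)^{m-m_0}\alpha\rceil$, and $c(m+R)=c(m)$.
\end{lemma}
\begin{proof}
By induction it suffices to treat $m=m_0+1$. Write $G_{m-1}=G'+\sum_{x\ge\alpha}H_xu^x$ with $G'\in\cI$. Since $s_{m-1}\le1/(4e)$, we have $v(H_x)\ge-C'-x/(4e)$. Put $\alpha'=\lceil3\alpha/2\rceil$, and divide:
\[\sum_{x\ge\alpha}H_xu^{px-\alpha'}=E_m^hH'+H''.\]
By Lemma~\ref{lem:remainder}, the remainder satisfies
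\[v_0(H'')\ge\min_{x\ge\alpha}\Bigl(-C'-\frac{x}{4e}+\frac{2x-3\alpha/2}{e}-h\Bigr)=\frac{\alpha}{4e}-C'-h>0.\]
So $G''=\phi(G')+u^{\alpha'}H''$ lies in $\cI$, and \eqref{eq:G} becomes
\[G_m=B_m^{-1}G''B_{m+R}+u^{\alpha'}(E_m^hB_m^{-1})H'B_{m+R}.\]
The first term on the right is polynomial, because the other two terms are. Its product with the monic polynomial $E_m^h$ lies in $\cI$, so by Gauss's lemma it lies in $\cI$ itself. Thus $G_m$ is good to order $\alpha'$.

Now reduce \eqref{eq:G} modulo $(u^\alpha,\varpi)$. The diagonal entries of $G_m$ and $G_{m-1}$ become units, so $u^{c_i(m)}$ and $u^{c_i(m+R)}$ generate the same ideal of $\F[u]/u^\alpha$. As $\alpha>eh$, the exponents agree.
\end{proof}

\begin{cor}\label{cor:periodic}
There is an $R$ for which the hypotheses of Lemma~\ref{lem:gain} can be satisfied, so $c(m)$ is eventually periodic. For any $R$ one may take $C'=\max(0,-v_0(\Phi^{R/f}))$ in that lemma, and the resulting finite test for periodicity succeeds for some $R$ and $m_0$.
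\end{cor}
\begin{proof}
By Lemma~\ref{lem:bounded}, $C'=2C$ works for every $R$. Fix $\alpha>4e(2C+h)$. The $g_m$ lie in a compact subset of $\GL_n(L[u]/u^\alpha)$, and the image of $\cI$ contains a neighbourhood of $1$. So there are multiples $m_0<m_0+R$ of $f$, with $m_0\ge3$, such that $g_{m_0}g_{m_0+R}^{-1}$ is good to order $\alpha$.

For the second statement, $Y_m\in\GL_n(\cO_\cE)$, so $v_{s_m}(G_m)\ge v_0(G_m)\ge v_0(\Phi^{R/f})$. For the $R$ just found, $G_m$ is good to arbitrarily high order as $m\to\infty$.
\end{proof}

From now on we fix such an $R$.

\begin{cor}\label{cor:inertia}
Theorem~\ref{thm:1} holds.
\end{cor}
\begin{proof}
Enlarging $L$ changes none of our matrices, so assume that $L\supset W(\F_{p^R})$. Let $m$ run through large multiples of $R$. The matrix $B'_m=\phi^R(Y_m)^{-1}Y_{m+R}$ lies in $\cI$, and its exponents $d=\nu(m+R)-p^R\nu(m)$ do not depend on $m$. Summing a geometric series gives
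\begin{equation}\label{eq:kappa}
p^m\kappa_i=\nu_i(m)+d_i/(p^R-1).
\end{equation}
Put $A'=\phi^{R-f}(A)\cdots\phi^f(A)A$. Iterating \eqref{eq:g} gives $B_m'G_m^{-1}g_m=\phi^R(g_m)A'$. Pass to a subsequence along which $g_m$, $G_m$ and $B_m'$ converge coefficientwise, to $g$, $G$ and $B'$ say. By Lemma~\ref{lem:gain}, $G$ lies in $\GL_n(\gS)$ and is upper triangular modulo $\varpi$. So $A''=B'G^{-1}$ reduces to an upper triangular matrix whose $i$th diagonal entry lies in $u^{d_i}\F[[u]]^\times$. Since $A''g=\phi^R(g)A'$, multiplication by $g$ identifies $T_R(A')[1/p]$ with $T_R(A'')[1/p]$.

Hence $T_R(A'')$ is a lattice in $V$, and its reduction has a filtration with $1$-dimensional graded pieces. The $i$th is spanned by a solution of $\phi^R(\xi)=u^{d_i}\eta\xi$, for some $\eta\in\F[[u]]^\times$. Such a $\xi$ has leading term a constant times $u^{d_i/(p^R-1)}$, so inertia acts on it through $\psi_{d_i/(p^R-1)}$. This is $\psi_{\kappa_i}$, by \eqref{eq:kappa} and because $R\mid m$.

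For the last assertion, each $\psi_{\kappa_i}|_{I_K}$ has order dividing $q^r-1$, since $n!\mid r$. So $(q^r-1)p^m\kappa_i/q^{2r}$ is an integer for large $m$. It equals the stated ceiling, because $0\le p^m\kappa_i-\nu_i(m)\le eh$. If $fr\mid m$, the corresponding power of $\omega_{fr}$ is $\psi_{\kappa_i}$.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $m$ run through the large multiples of $f$ in a fixed class modulo $R$, and let $g$ be a limit point of these $g_m$. There are $\delta_m\to\infty$ with the following property: for each $z\in g_m^{-1}\cO[u]^n$ there is $z'\in g^{-1}\gS^n$ with $v_{1/m}(z-z')\ge\delta_m$, and for each $z'$ there is such a $z$.
\end{lemma}
\begin{proof}
The matrix $g_mg^{-1}$ is a limit of products $G_mG_{m+R}\cdots G_{m+jR}$. By Lemma~\ref{lem:gain} it is therefore good to an order $\alpha_m$ which grows exponentially, and its determinant at $0$ is a unit. So the two lattices agree modulo $u^{\alpha_m}$. All their elements have $v_{s_m}\ge-C$, so we can take $\delta_m=-C+\alpha_m(1/m-s_m)$.
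\end{proof}

\begin{cor}\label{cor:frob}
Theorem~\ref{thm:2} holds.
\end{cor}
\begin{proof}
We may fix the class of $m$ modulo $R$, and take $g$ as in Lemma~\ref{lem:limit}. The integral solutions of $(*_m)$ are the vectors $y=X_mz$ with $z\in g_m^{-1}\cO[u]^n$. By Proposition~\ref{prop:kisin}(1), $y^{(j)}=X_m\Psi^jz$. Choose a distinguished polynomial $Q$ such that each
\[U_j(z)=(-1)^jQ\det(z,\dots,\widehat{\Psi^jz},\dots,\Psi^nz)\]
is a polynomial over $\gS$ in the coordinates of the $\phi^{fi}(z)$. Then $\sum U_j(z)\Psi^jz=0$ and $QW_j(y)=\det(X_m)U_j(z)$. Leading terms are multiplicative up to $1+\varpi\cO$, so we may replace $W_j(y)$ by $U_j(z)$ in the statement of the theorem. If $z$ and $z'$ correspond as in Lemma~\ref{lem:limit}, then
\begin{equation}\label{eq:close}
v_{1/m}(U_j(z)-U_j(z'))\ge\delta_m-nC\to\infty.
\end{equation}

The function $U_n$ does not vanish identically on $g^{-1}\gS^n$. Indeed, the $\phi^{fi}(A)$ are invertible at $u=p^2$, and by interpolation we can prescribe the values there of $z,\phi^f(z),\dots,\phi^{f(n-1)}(z)$ for a polynomial vector $z$. We then multiply $z$ by a power of $p$.

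For non-zero $F\in\gS[1/p]$, let $\deg_0F$ be the degree of its $0$-leading term. Let $(\mu,x)$ be the lexicographically least value of $(v_0(U_n(z')),\deg_0U_n(z'))$ on $g^{-1}\gS^n$. Since $v(L^\times)$ is discrete, for large $m$ the least value of $v_{1/m}(U_n(z'))$ is $\mu+x/m$, and only those $z'$ with the pair $(\mu,x)$ attain it. So if $z$ is a minimiser as in the theorem, \eqref{eq:close} shows that a corresponding $z'$ has the pair $(\mu,x)$.

Apply Lemma~\ref{lem:newton} to this $z'$. Every $U_j(z')$ has $v_0\ge\mu$, with equality for $j=0$ and $j=n$. As $U_0/Q=\pm\phi^f(U_n/Q)/\det A$, the integer $x^*=\max(x,\deg_0U_0(z'))$ is independent of $m$ and $z'$. Take $m$ so large that $x^*/m<v(\varpi)$ and the bound in \eqref{eq:close} exceeds $\mu+v(\varpi)$. There are now two cases for each $j$.
\begin{enumerate}
\item If $v_0(U_j(z'))=\mu$ and $\deg_0U_j(z')\le x^*$, then the $(1/m)$-leading term of $U_j(z)$ is the $0$-leading term of $U_j(z')$, up to a factor in $1+\varpi\cO$.
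\item Otherwise $v_{1/m}(U_j(z))>\mu+x^*/m$. So either $j\notin J$, or the leading term of $U_j(z)$ has degree greater than $x^*$.
\end{enumerate}
The indices $0$ and $n$ fall under (1), so points of height greater than $x^*$ lie strictly above the convex hull. Hence the monomials of the theorem and those of Lemma~\ref{lem:newton} have the same attached representation, namely $\Vbar$.
\end{proof}

Finally, let $V$ be a de Rham representation of $G_F$, with $F/\Q_p$ finite. By the $p$-adic monodromy theorem (see \cite{Ber}), $V$ becomes semistable over a finite Galois extension $K/F$. We twist as before, and enlarge $L$ when necessary.

\begin{cor}\label{cor:dR}
\begin{enumerate}
\item Let $w\in G_F$ lift a positive power of Frobenius, and let $F_w$ be its fixed field in $K^{\mathrm{ur}}$. Then $F_w/F$ is finite and $V$ is semistable over $F_w$, so Theorem~\ref{thm:2} over $F_w$ gives the characteristic polynomial of $w$ on $\Vbar$. These polynomials determine $\Vbar$.
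\item Let $\gamma\in I_F$ have pro-order prime to $p$. Choose $\pi$ with $\gamma(\pi)=[\zeta]\pi$ for some $\zeta\in\F_q^\times$, and choose the basis of $D_0$ with $\gamma\epsilon_i=\chi_i\epsilon_i$. Then the eigenvalues of $\gamma$ on $\Vbar$ are the reductions of $\chi_i\,\gamma(\pi^{\kappa_i})/\pi^{\kappa_i}$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) The closed subgroup of $\operatorname{Gal}(K^{\mathrm{ur}}/F)$ generated by $w$ is open and meets inertia trivially. So $F_w/F$ is finite and $F_w^{\mathrm{ur}}=K^{\mathrm{ur}}$. Such $w$ are dense in $G_F$, and the Brauer--Nesbitt theorem applies.

(2) A suitable $\pi$ exists because $K/K^\gamma$ is totally and tamely ramified. We can also arrange that $\gamma(\pi^\flat)=\zeta\pi^\flat$, choosing the roots one at a time, since an affine transformation of $\F_p$ of order prime to $p$ has a fixed point. Then $\gamma(u)=[\zeta]u$ and $\gamma(\ell)=\ell$, so Kisin's constructions are $\gamma$-equivariant by transport of structure. Explicitly, put $\Gamma=\operatorname{diag}(\chi_i)$. There is $S\in\GL_n(\gS[1/p])$ with $\Gamma\gamma(X_m)=X_mS$ whenever $f\mid m$, and $\gamma$ acts on $T(A)[1/p]$ by $z\mapsto S\gamma(z)$.

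For $f\mid m$, the map $y\mapsto\Gamma\gamma(y)$ preserves $(*_m)$. So $\Gamma\gamma(Y_m)=Y_mS_m$ with $S_m\in\cI$, and the diagonal entries of $S_m$ reduce to $\bar\chi_i\zeta^{\nu_i(m)}$. Moreover $g_mS=S_m\gamma(g_m)$. In the proof of Corollary~\ref{cor:inertia}, take a subsequence of the factorials along which $S_m$ also converges, to $S'$ say. Then $\gamma$ acts on $T_R(A'')$ by $z\mapsto S'\gamma(z)$. By \eqref{eq:kappa}, it acts on the $i$th graded piece of the reduction by
\[\bar\chi_i\,\zeta^{\nu_i(m)}\,\frac{\gamma(u^{d_i/(p^R-1)})}{u^{d_i/(p^R-1)}}=\bar\chi_i\,\Bigl(\overline{\gamma(\pi^{\kappa_i})/\pi^{\kappa_i}}\Bigr)^{p^m}.\]
For $m$ a large factorial, the exponent $p^m$ has no effect.
\end{proof}

\end{document}
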